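\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm e}
\newcommand{\st}{\operatorname{st}}

\title{On Measurable Isomorphism of Cantor Minimal Systems of Finite Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An ergodic transformation has rank at most $r$ if every finite partition can be approximated by $r$ Rokhlin towers. Foreman, Rudolph and Weiss proved that isomorphism is a Borel relation in rank one. We prove that in rank two it is complete analytic, and that the same holds for the factor relation. The examples are uniquely ergodic Cantor minimal systems of topological rank at most three.
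\end{abstract}
\maketitle

\section{Introduction}

The {\it rank} of an ergodic transformation is the least number of Rokhlin towers that suffices to approximate every finite partition \cite{Fe}. The {\it topological rank} of a Cantor minimal system is defined similarly, by means of nested partitions into clopen towers. It is the least bound on the number of vertices per level in a Bratteli--Vershik model \cite{HPS,DM,DDMP}. Primitive substitutions, linearly recurrent subshifts and codings of minimal interval exchanges have finite rank in both senses.

\smallskip
Finite topological rank is a strong restriction on factor maps. By a theorem of Downarowicz and Maass \cite{DM}, a system with this property is an odometer or a subshift. Golestani and Hosseini \cite{GH} proved that its Cantor factors again have finite topological rank, and they gave a combinatorial criterion for two diagrams to define conjugate systems. Espinoza \cite{Es} proved that a subshift of finite topological rank has only finitely many aperiodic symbolic factors up to conjugacy. For subshifts, conjugacy and factoring are given by block codes, so they are Borel relations. Orbit equivalence of minimal subshifts of a given topological rank is also Borel \cite{GLS}, and conjugacy of Toeplitz subshifts of topological rank two is hyperfinite \cite{GLPS}. With no bound on the rank, conjugacy of Cantor minimal systems is not Borel \cite{DKKKG}.

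\smallskip
In the measurable category the two extreme cases were settled by Foreman, Rudolph and Weiss \cite{FRW}. They proved that isomorphism of ergodic transformations is complete analytic, using a construction that puts no bound on the rank. They also proved, from King's weak closure theorem \cite{Ki}, that isomorphism is Borel in rank one. One may therefore hope that finite rank makes measurable isomorphism and factoring accessible to a Borel criterion, as it does for their topological versions. Our main result shows that this fails at the first possible value of the rank.

\begin{theorem}\label{main}
There is a continuous map that assigns to each tree $\cT$ on $\N$ two simple properly ordered Bratteli diagrams $B^0_\cT$ and $B^1_\cT$, with three vertices at every level $m\geq1$, such that the following hold.
\begin{enumerate}
\item Both Vershik systems are uniquely ergodic, and have rank at most two with respect to their invariant measures.
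\item If $\cT$ has an infinite branch, the two systems are measurably isomorphic.
\item If $\cT$ has no infinite branch, neither is a measurable factor of the other.
\end{enumerate}
Moreover, all these systems are measurably isomorphic to extensions of one fixed odometer by one fixed compact abelian group.
\end{theorem}

\begin{corollary}\label{cor1}
On the ergodic transformations of rank at most two, each of the following relations is complete analytic, and hence not Borel: isomorphism, weak isomorphism, and being a factor.
\end{corollary}

\begin{corollary}\label{cor2}
No Borel condition on pairs of ordered Bratteli diagrams of rank three characterizes measurable isomorphism, or measurable factoring, of uniquely ergodic minimal Vershik systems.
\end{corollary}

By the rank one theorem of \cite{FRW}, the value two is optimal for isomorphism. The last assertion of Theorem \ref{main} gives a second sharp threshold. Ergodic group rotations are classified by their eigenvalues, whereas isomorphism is not Borel for their compact abelian extensions. We know of no earlier result that decides the Borel character of isomorphism on the transformations of rank at most $r$, for any finite $r\geq2$. The proof does not use \cite{FRW}, so it also gives a short proof that isomorphism of ergodic transformations is complete analytic.

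\smallskip
To prove Theorem \ref{main} we build two skew products over an odometer. An isomorphism between them induces a rotation of the odometer, and this rotation must solve one cohomological equation for each node of a tree. The equations say that its coordinates form a flow modulo $1$, with a source of size $1/2$ at the root. Such a flow exists exactly when there is an infinite branch. To make the equations take this form, we must prevent the rotation from moving the dyadic coordinate of the odometer. We do so with blocks whose two halves have different periods. Each half contributes one Rokhlin tower, and this is why the rank is at most two.

The plan of reducing trees to pairs of transformations is that of \cite{FRW}. Our cocycles are built on generalized Morse sequences \cite{Ke}, and we use periodic approximation as in Katok and Stepin \cite{KS}. The description of maps between group extensions by cohomological equations is classical \cite{Ne}. Kwiatkowski and Lacroix \cite{KL} showed that the weak closure theorem fails in finite rank. Symbolic models that absorb the spacers of a rank one construction appear in \cite{AFP}.

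\medskip
Section 2 contains the definitions and a lemma on blocks. The skew products are defined in Section 3, and their Bratteli--Vershik models are constructed in Section 4. In Section 5 we determine when they are isomorphic and prove Theorem \ref{main}.

\section{Preliminaries}

\subsection{Measure-Preserving Systems and Rank.}
A {\it transformation} is an invertible measure-preserving map $S$ of a standard probability space. A {\it factor map} from $S$ to $S'$ is a measure-preserving map $\Phi$ with $\Phi\circ S=S'\circ\Phi$ almost everywhere. Two transformations are {\it weakly isomorphic} if each is a factor of the other.

A {\it Rokhlin tower} is a family of disjoint sets $A,SA,\dots,S^{n-1}A$, called its {\it floors}. We say that $S$ has {\it rank at most $r$} if, for every finite partition and every $\delta>0$, there are at most $r$ disjoint towers such that each atom of the partition agrees with a union of floors up to measure $\delta$. The transformations of $[0,1]$ form a Polish group in the weak topology. The ergodic ones of rank at most $r$ form a $G_\delta$ subset, and the three relations in Corollary \ref{cor1} are analytic.

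We write $\e(t)=\exp(2\pi it)$, and $\|t\|$ for the distance from $t$ to the nearest integer.

\subsection{Ordered Bratteli Diagrams.}
We describe an ordered Bratteli diagram by words. The first level is specified by the number of edges from the root to each vertex. For $m\geq1$, each vertex of level $m+1$ is given a nonempty word in the vertices of level $m$, which lists the sources of its incoming edges in order. Diagrams are close when their first levels coincide up to a large depth.

Suppose that the word of each vertex contains all vertices of the preceding level, and that at each level all words begin and end with one fixed vertex. Then the diagram $B$ is simple and properly ordered. If its path space $X_B$ is infinite, the Vershik map $T_B$ is a minimal homeomorphism of the Cantor set $X_B$ \cite{HPS}.

The finite paths from the root to a vertex, taken in order, define the floors of a clopen tower. The map $T_B$ sends each floor except the last onto the next one. The tower of a vertex of level $m+1$ passes through the towers of level $m$ in the order given by its word. The floors of level $m$ partition $X_B$. These partitions are nested and separate points.

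\subsection{Trees.}
Let $\N=\{1,2,\dots\}$. A {\it tree} on $\N$ is a nonempty set of finite sequences of elements of $\N$ that is closed under taking initial segments. Trees form a compact metrizable space in the product topology. The set of trees with an infinite branch is complete analytic \cite[Theorem 27.1]{Kec}. That is, it is analytic, and every analytic subset of a Polish space is its preimage under a Borel map. In particular it is not Borel.

\subsection{Blocks with Two Periods.}
The next lemma provides blocks that are regular on each half, but whose increments do not correlate perfectly with any nontrivial shift.

\begin{lemma}\label{blocks}
Let $p$ be an odd prime and $Q\in\N$. Let $s$ be a sufficiently large power of $2$, put $R=s^2$, and let $r_1,r_2$ be primes with $s<r_1<2s<r_2<4s$. Then there are functions $\beta_1,\beta_2:\Z\to\Z/p$ with
\[
\beta_i(d+r_i)=\beta_i(d)+1\qquad(d\in\Z)
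\]
and with the following property. Define $b$ on $\Z/R=\{0,\dots,R-1\}$ to be $\beta_1$ on $[0,R/2)$ and $\beta_2$ on $[R/2,R)$. Put $\Delta(d)=b(d+Q)-b(d)$. Then, for every $(a,j)\in\Z/p\times\Z/R$ other than $(1,0)$,
\[
\#\{d\in\Z/R:\ \Delta(d+j)\neq a\Delta(d)\}\geq R/100 .
\]
\end{lemma}

\begin{proof}
Choose functions $\Delta_i:\Z/r_i\to\Z/p$, $i=1,2$, with independent uniform values. Fix $i,i'\in\{1,2\}$, $a\in\Z/p$, $j\in\Z$, and an interval $I$ of $r_1$ consecutive integers. Call $(i,i',a,j)$ {\it trivial} if $i=i'$, $a=1$ and $r_i$ divides $j$. In a nontrivial case, each of the events
\begin{equation}\label{event}
\Delta_{i'}(d+j)\neq a\Delta_i(d)\qquad(d\in I)
\end{equation}
has probability $1-1/p\geq2/3$. Each event shares a random variable with at most two others. So we can select at least $r_1/3$ independent events. By Hoeffding's inequality, at least $r_1/6$ of them occur, except with probability at most $\exp(-r_1/54)$.

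By periodicity there are only $O(ps^3)$ cases. For large $s$ we can therefore fix $\Delta_1,\Delta_2$ that work in all nontrivial cases. Change one value of each $\Delta_i$ so that the sum of its values is $Q$ modulo $p$. This affects at most four events in each case. Hence \eqref{event} still holds for at least $r_1/10$ elements of $I$.

Since $Q$ and $r_i$ are coprime for large $s$, there is a function $\beta_i$ with
\[
\beta_i(d+r_i)=\beta_i(d)+1,\qquad \beta_i(d+Q)=\beta_i(d)+\Delta_i(d).
\]
Indeed, the only compatibility condition is that $r_i$ steps of size $Q$ have the same effect as $Q$ steps of size $r_i$, and this is the condition on the sum. We have $\Delta(d)=\Delta_i(d)$ whenever $d$ and $d+Q$ both lie in the $i$th half of $[0,R)$.

Now let $(a,j)\neq(1,0)$. First suppose that $j$ has a representative with $|j|\leq R/4$. As $R<r_1r_2$, the case $(i,i,a,j)$ is nontrivial for some $i$. There is an interval of at least $R/4$ values of $d$ for which $d$ and $d+j$ both lie in the $i$th half. Otherwise take the representative $j\in(R/4,3R/4)$. There is then an interval of at least $R/4$ values of $d$ for which $d$ lies in the first half and $d+j$ in the second.

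In either case, remove the last $Q$ elements of this interval and cut the rest into pieces of length $r_1$. We obtain at least $(R/4-Q-r_1)/10$ values of $d$ with $\Delta(d+j)\neq a\Delta(d)$. This exceeds $R/100$ for large $s$.
\end{proof}

\section{Trees and Skew Products}

We first fix two compact groups and a sequence of parameters. None of them depends on the tree.

\begin{definition}
A {\it node} is a finite sequence $\nu=((a_1,m_1),\dots,(a_k,m_k))$ of pairs of positive integers, with $m_1<\dots<m_k$ and $a_j\leq m_j$ for all $j$. Its {\it label} is $\bar\nu=(a_1,\dots,a_k)$ and its {\it stage} is $\st(\nu)=m_k$. The empty sequence $\emptyset$ is a node of stage $0$, called the {\it root}. The {\it children} of $\nu$ are the nodes obtained by appending one pair. The finite set of nodes of stage at most $m$ is denoted by $N_m$.
\end{definition}

Choose pairwise distinct odd primes $p_\nu$, for all nodes $\nu$, and $q_\nu$, for all $\nu\neq\emptyset$, with $q_\nu\geq2^{\st(\nu)}$. Put $q_\emptyset=1$, and let
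\[
G=\Z_2\times\prod_\nu\Z/q_\nu,\qquad K=\prod_\nu\Z/p_\nu ,
\]
where $\Z_2$ is the group of $2$-adic integers. We write $x=(x_*,(x_\nu)_\nu)$ for a point of $G$, and $\kappa$ for Haar measure on $G$. The integers embed diagonally in $G$ as a dense subgroup, and $x\mapsto x+1$ is an odometer. Set
\[
P_m=\prod_{\nu\in N_m}p_\nu,\qquad Q_m=\prod_{\nu\in N_m}q_\nu,\qquad K_m=\prod_{\nu\in N_m}\Z/p_\nu .
\]
We regard $K_m$ as a subgroup of $K$ by extension by zero, and we write $y|_{N_m}$ for the projection of $y\in K$ to $K_m$.

\subsection{The Parameters.}
Put $h_0=f_1=1$. Whenever $h_m$ is defined, let $H_m=h_mQ_m$. Suppose that $h_{m-1}$ and $f_m$ have been chosen. Take a large power $s_m$ of $2$ and primes $s_m<r_{m,1}<2s_m<r_{m,2}<4s_m$. Set
\begin{gather*}
R_m=s_m^2,\qquad h_m=R_mh_{m-1},\qquad n_{m,i}=H_{m-1}P_{m-1}r_{m,i},\\
g_m=2f_m+n_{m,1}+n_{m,2}+f_mn_{m,1}.
\end{gather*}
We require that $s_m>\max(f_m,Q_{m-1})$, that Lemma \ref{blocks} apply with $Q=Q_{m-1}$ and $p=p_\nu$ for every $\n\in N_{m-1}$, and that
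\begin{equation}\label{growth}
28\,|N_{m-1}|\,g_m\leq2^{-m}h_m .
\end{equation}
This is possible because $g_m=O(s_m)$, while $h_m\geq s_m^2$. Then let $f_{m+1}$ be a prime larger than both $2^mg_m$ and $H_mP_m$.

These choices give
\begin{equation}\label{coprime}
H_{m-1}\leq2^{-m}h_m,\qquad \gcd(f_m,n_{m,1})=1,\qquad \gcd(r_{m,i},Q_{m-1})=1 .
\end{equation}
The group $G$ is the inverse limit of the groups $\Z/H_m$. For $\xi\in H_m^{-1}\Z$ and $x\in G$, we write $\xi x$ for the class of $\xi\cdot(x\bmod H_m)$ modulo $1$.

\subsection{The Cocycles.}
Fix a tree $\cT$ and $\eps\in\{0,1\}$. For each $m\geq1$ we define two functions $u_m,v^\eps_m:G\to K_{m-1}$, both depending only on $x\bmod H_m$.

Apply Lemma \ref{blocks} in each coordinate of $K_{m-1}$. This gives $\beta_{m,1},\beta_{m,2}:\Z\to K_{m-1}$ and $b_m:\Z/R_m\to K_{m-1}$. Put
\[
d_m(x)=\left\lfloor\frac{x\bmod h_m}{h_{m-1}}\right\rfloor\in\{0,\dots,R_m-1\},\qquad u_m(x)=b_m(d_m(x)).
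\]
Note that $u_m$ depends only on $x_*$.

For $\nu\in N_{m-1}$, let $\mathcal C_m(\nu)$ be the set of children $\eta\in N_m$ of $\nu$ with $\bar\eta\in\cT$. Let $\xi_{\nu,m}$ be the number in $(0,1/h_m]$ such that
\[
\xi_{\nu,m}\equiv\sum_{\eta\in\mathcal C_m(\nu)}\frac1{q_\eta}-\frac1{q_\nu}\pmod{h_m^{-1}\Z}.
\]
Then $\xi_{\nu,m}\in H_m^{-1}\Z$. Let $c_\emptyset=1/2$, and $c_\nu=0$ for $\nu\neq\emptyset$. Let $\psi$ be the indicator function of the arc $[0,1/2)$ of $\mathbb R/\Z$. Define
\[
v^\eps_{m,\nu}(x)=\psi(\xi_{\nu,m}x+\eps c_\nu)\in\Z/p_\nu\quad(\nu\in N_{m-1}),\qquad w^\eps_m=u_m+v^\eps_m .
\]

The variable $\xi_{\nu,m}x$ is uniformly distributed on a subgroup of the circle of order at least $h_m$. The set where $\psi$ differs from its translate by $\delta$ consists of two arcs of length $\|\delta\|$. Hence, for all real $c$ and $\delta$,
\begin{equation}\label{arcs}
\Big|\,\kappa\{x:\psi(\xi_{\nu,m}x+c+\delta)\neq\psi(\xi_{\nu,m}x+c)\}-2\|\delta\|\,\Big|\leq\frac2{h_m}.
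\end{equation}
Also, $u_m(x+1)=u_m(x)$ unless $x+1\equiv0\pmod{h_{m-1}}$. It follows that, for every $\nu$ and every integer $t\geq0$,
\begin{equation}\label{slow}
\begin{aligned}
\kappa\{v^\eps_{m,\nu}(x+t)\neq v^\eps_{m,\nu}(x)\}&\leq 4t/h_m,\\
\kappa\{w^\eps_{m,\nu}(x+t)\neq w^\eps_{m,\nu}(x)\}&\leq 5t/h_{m-1}.
\end{aligned}
\end{equation}
We will often use the bound $\sum_{n\geq m}1/h_n\leq2/h_m$.

\begin{definition}
The {\it skew products associated to $\cT$} are the transformations $S^0,S^1$ of $G\times K$, with Haar measure, given by
\[
S^\eps(x,y)=(x+1,\ y+\varphi^\eps(x)),\qquad \varphi^\eps(x)=\sum_{m\geq1}\big(w^\eps_m(x+1)-w^\eps_m(x)\big).
\]
\end{definition}

By \eqref{slow} and the Borel--Cantelli lemma, each coordinate $\varphi^\eps_\nu$ is a finite sum almost everywhere. The functions $w^\eps_1,\dots,w^\eps_m$ depend only on which of finitely many labels belong to $\cT$, and \eqref{slow} is uniform in $\cT$. So the maps $\cT\mapsto S^\eps$ are continuous for the weak topology.

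\section{Rank of the Skew Products}

In this section $\cT$ and $\eps$ are fixed, and we omit the superscript $\eps$. We first approximate $S$ by permutations that have two cycles.

For $m\geq1$ let $C_m$ be the disjoint union of the sets
\[
C_{m,i}=\Z/H_{m-1}\times\Z/r_{m,i}\times K_{m-1}\qquad(i=1,2).
\]
Define a permutation $\tau_m$ of $C_m$ by setting, on $C_{m,i}$,
\[
\tau_m(z,d,k)=\begin{cases}(z+1,\ d+1,\ k+\beta_{m,i}(d+1)-\beta_{m,i}(d))&\text{if }h_{m-1}\mid z+1,\\ (z+1,\ d,\ k)&\text{otherwise.}\end{cases}
\]
This makes sense because the increments of $\beta_{m,i}$ have period $r_{m,i}$.

For $z\in\Z/H_m$ and $k\in K_m$, let $i=1$ if $d_m(z)<R_m/2$, and $i=2$ otherwise. Put
\[
L_m(z,k)=\big(z\bmod H_{m-1},\ d_m(z)\bmod r_{m,i},\ (k+w_m(z))|_{N_{m-1}}\big)\in C_{m,i}.
\]
Define $\rho_m:C_{m+1}\to C_m$ and $\lambda_m:G\times K\to C_m$ by
\[
\rho_m(z,d,k)=L_m(z,k),\qquad \lambda_m(x,y)=L_m\Big(x\bmod H_m,\ \big(y-\textstyle\sum_{n\leq m}w_n(x)\big)\big|_{N_m}\Big).
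\]
The value $\lambda_m(x,y)$ determines $x\bmod H_{m-1}$ and $y|_{N_{m-1}}$. So the maps $\lambda_m$, for $m$ beyond any given index, separate points.

\begin{lemma}\label{cycles}
The following hold for every $m\geq1$.
\begin{enumerate}
\item Each $C_{m,i}$ is a single cycle of $\tau_m$, of length $n_{m,i}$.
\item In each cycle $C_{m+1,i}$, the proportion of points $c$ with $\rho_m\tau_{m+1}c\neq\tau_m\rho_mc$ is at most $6|N_{m-1}|/h_m$.
\item The set where $\lambda_m\circ S\neq\tau_m\circ\lambda_m$ has measure at most $2^{-m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{coprime}, the pair $(z,d)$ first returns to its initial value after $H_{m-1}r_{m,i}$ steps. During this time $d$ goes $Q_{m-1}$ times around $\Z/r_{m,i}$. So $k$ increases by $Q_{m-1}\cdot(1,\dots,1)$, which generates the cyclic group $K_{m-1}$. This proves (1).

Call $z\in\Z/H_m$ {\it exceptional} if $h_m/2$ divides $z+1$, or if $v_m(z+1)\neq v_m(z)$. By \eqref{slow}, the proportion of exceptional $z$ is at most $(2+4|N_{m-1}|)/h_m\leq6|N_{m-1}|/h_m$. If $z$ is not exceptional, then $d_m(z)$ and $d_m(z+1)$ lie in the same half of $[0,R_m)$, and the definitions give
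\begin{equation}\label{step}
L_m(z+1,k)=\tau_mL_m(z,k).
\end{equation}
For such $z$ we also have $\tau_{m+1}(z,d,k)=(z+1,d,k)$. This proves (2).

Finally, \eqref{step} gives $\lambda_mS(x,y)=\tau_m\lambda_m(x,y)$ provided that $x\bmod H_m$ is not exceptional, and that $w_{n,\nu}(x+1)=w_{n,\nu}(x)$ for all $n>m$ and $\nu\in N_{m-1}$. By \eqref{slow}, these conditions fail on a set of measure at most $16|N_{m-1}|/h_m$. Now (3) follows from \eqref{growth}.
\end{proof}

The two cycles will become two towers of a Bratteli diagram. A third tower fills the gaps between them.

\begin{proposition}\label{model}
There is a simple properly ordered Bratteli diagram $B$, with three vertices at each level $m\geq1$ and depending continuously on $\cT$, such that $(X_B,T_B)$ is uniquely ergodic and measurably isomorphic to $S$. Moreover, $S$ is ergodic and has rank at most two.
\end{proposition}

\begin{proof}
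The vertices of level $m$ are called $W_{m,1}$, $W_{m,2}$ and $F_m$. Their towers will have heights $n_{m,1}$, $n_{m,2}$ and $f_m$. At level $1$ we achieve this by the choice of the edges from the root. We label the floors of $W_{m,i}$ by the points of $C_{m,i}$, in cyclic order starting from $(0,0,0)$.

By \eqref{coprime}, every integer $g\geq g_m$ is the total height of a word
\begin{equation}\label{filling}
F_m\,W_{m,1}\,W_{m,2}\,(W_{m,1})^{\alpha}\,(F_m)^{\alpha'}\,F_m,\qquad \alpha\geq0,\quad 0\leq\alpha'<n_{m,1}.
\end{equation}
Indeed, $g'=g-2f_m-n_{m,1}-n_{m,2}$ is at least $f_mn_{m,1}$, and it suffices to choose $\alpha'$ with $\alpha'f_m\equiv g'\pmod{n_{m,1}}$. We call \eqref{filling} the {\it filling} of length $g$. At most $g_m$ of its floors belong to copies of $F_m$.

The word of $F_{m+1}$ is the filling of length $f_{m+1}$. Since $f_{m+1}\geq2^mg_m$, the copies of $F_m$ occupy a proportion at most $2^{-m}$ of it.

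To define the word of $W_{m+1,i}$, list the points of $C_{m+1,i}$ in order. Cut the list after every $c$ with $\rho_m\tau_{m+1}c\neq\tau_m\rho_mc$, and call the pieces {\it runs}. Along a run, the images under $\rho_m$ follow one cycle of $\tau_m$. In each run consider the complete passages through this cycle that start at $(0,0,0)$. {\it Keep} those that leave at least $g_m$ positions between themselves and each end of the run.

Every maximal interval of positions that are not kept has length at least $g_m$. Here we use that $n_{m+1,i}\geq h_m\geq g_m$. Replace each kept passage by the corresponding letter $W_{m,1}$ or $W_{m,2}$, and replace each maximal interval of other positions by the filling of the same length. The result is the word of $W_{m+1,i}$, and its total height is $n_{m+1,i}$.

By Lemma \ref{cycles}(2) there are at most $7|N_{m-1}|\,n_{m+1,i}/h_m$ runs. Each contains at most $4g_m$ positions that are not kept. By \eqref{growth}, the proportion of floors of $W_{m+1,i}$ that are not kept is at most $2^{-m}$.

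All words contain the three letters, and they begin and end with $F_m$. So $B$ is simple and properly ordered, and $X_B$ is a Cantor set. The words of level $m+1$ depend only on $w_1,\dots,w_m$, so $B$ depends continuously on $\cT$.

\smallskip
We now compare $T_B$ with $S$. If $\omega\in X_B$ lies in $W_{m,1}$ or $W_{m,2}$, let $\ell_m(\omega)\in C_m$ be the label of its floor. Call $\omega$ {\it $m$-good} if it lies in a kept floor of $W_{m+1,1}$ or $W_{m+1,2}$. In that case
\begin{equation}\label{labels}
\ell_m(\omega)=\rho_m(\ell_{m+1}(\omega)).
\end{equation}
Let $Z$ be the Borel set of points that are $m$-good for all large $m$.

Let $\mu$ be any $T_B$-invariant probability measure. The floors of a tower have equal measure, so the estimates above show that the tower $F_m$ has measure at most $2^{-m}$. The points that are not $m$-good then have measure at most $2^{-m}+2^{-m-1}$. Hence $\mu(Z)=1$.

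For $\omega\in Z$ and large $m$, write $\ell_{m+1}(\omega)=(z_m,d,k_m)$ and put
\[
y_m=k_m+\sum_{n\leq m}w_n(z_m)\in K_m .
\]
By \eqref{labels}, we have $z_{m-1}=z_m\bmod H_{m-1}$ and $y_{m-1}=y_m|_{N_{m-1}}$ for large $m$. So the pairs $(z_m,y_m)$ define a point $\pi(\omega)\in G\times K$, and
\[
\lambda_m(\pi(\omega))=\ell_m(\omega)\qquad\text{for all large }m.
\]
The Borel map $\pi:Z\to G\times K$ is injective, because the floors of all large levels determine $\omega$.

Conditionally on either tower $W_{m+1,i}$, the label $\ell_{m+1}$ is uniformly distributed on $C_{m+1,i}$. Thus $(z_m,y_m)$ is uniformly distributed on $\Z/H_m\times K_m$. These two towers have total measure tending to $1$. It follows that $\pi_*\mu$ is Haar measure.

For almost every $\omega$ and all large $m$ we have $\ell_m(T_B\omega)=\tau_m\ell_m(\omega)$. Together with Lemma \ref{cycles}(3) and the Borel--Cantelli lemma, this gives
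\[
\lambda_m(\pi T_B\omega)=\tau_m\lambda_m(\pi\omega)=\lambda_m(S\pi\omega)\qquad\text{for all large }m.
\]
So $\pi\circ T_B=S\circ\pi$ almost everywhere, and $\pi$ is an isomorphism.

For every Borel set $A\subseteq X_B$, the number $\mu(A)$ is the Haar measure of $\pi(A\cap Z)$. Neither $Z$ nor $\pi$ depends on $\mu$. Therefore $\mu$ is unique, and $S$ is ergodic. Finally, the partitions into floors generate the Borel sets, and the measure of $F_m$ tends to $0$. So the towers $W_{m,1}$ and $W_{m,2}$ show that the rank is at most two.
\end{proof}

\section{Isomorphism}

For $\theta\in G$ with $\theta_*=0$, and for $\nu\in N_{m-1}$, put
\begin{equation}\label{defect}
\delta_{\nu,m}(\theta)=\xi_{\nu,m}\theta+c_\nu=\sum_{\eta\in\mathcal C_m(\nu)}\frac{\theta_\eta}{q_\eta}-\frac{\theta_\nu}{q_\nu}+c_\nu\pmod1 .
\end{equation}
The second equality holds because $h_m^{-1}\theta=0$. Thus $\delta_{\nu,m}(\theta)$ measures how far the numbers $\theta_\eta/q_\eta$ are from satisfying the conservation law of a flow at the node $\nu$. Note that $c_\nu=-c_\nu$ modulo $1$.

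\begin{proposition}\label{branch}
If $\cT$ has an infinite branch, then $S^0$ and $S^1$ are isomorphic.
\end{proposition}

\begin{proof}
Let $(a_1,a_2,\dots)$ be a branch. Call a node {\it active} if its label is an initial segment of this branch. We construct $\theta\in G$ with $\theta_*=0$, and with $\theta_\nu=0$ for every node $\nu$ that is not active. We proceed by induction on the length of the node, starting from $\theta_\emptyset=0$.

Let $\nu$ be an active node of length $k$, with $\theta_\nu$ already defined. For every $m\geq\max(a_{k+1},\st(\nu)+1)$ it has exactly one active child $\eta_m$ of stage $m$, and it has no other active children. Choose the coordinates $\theta_{\eta_m}$ one after another so that
\[
\|\delta_{\nu,m}(\theta)\|\leq1/q_{\eta_m}\leq2^{-m}.
\]
This is possible because $\theta_{\eta_m}/q_{\eta_m}$ can be any multiple of $1/q_{\eta_m}$. If $\nu$ is not active, then none of its children is active, and $\delta_{\nu,m}(\theta)=0$. So $\sum_m\|\delta_{\nu,m}(\theta)\|<\infty$ for every $\nu$.

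Since $\theta_*=0$, we have $u_m(x+\theta)=u_m(x)$. By \eqref{arcs},
\[
\kappa\{w^1_{m,\nu}(x+\theta)\neq w^0_{m,\nu}(x)\}\leq2\|\delta_{\nu,m}(\theta)\|+2/h_m\qquad(\nu\in N_{m-1}).
\]
Hence each coordinate of
\[
J(x)=\sum_m\big(w^1_m(x+\theta)-w^0_m(x)\big)
\]
is a finite sum almost everywhere. We have $J(x+1)-J(x)=\varphi^1(x+\theta)-\varphi^0(x)$. So $(x,y)\mapsto(x+\theta,\ y+J(x))$ is an isomorphism from $S^0$ to $S^1$.
\end{proof}

For the converse we must control all factor maps. This is where Lemma \ref{blocks} is used.

\begin{lemma}\label{rigid}
Let $\eps,\eps'\in\{0,1\}$, and let $\Phi$ be a factor map from $S^\eps$ to $S^{\eps'}$. Then the first coordinate of $\Phi(x,y)$ is $x+\theta$, for some $\theta\in G$ with $\theta_*\in\Z$. Moreover, for every node $\nu$ and every sequence of nonnegative integers $t_m\in H_{m-1}\Z$,
\begin{equation}\label{test}
\kappa\Big\{x:\ \sum_{n\geq1}\big(\gamma_n(x+t_m)-\gamma_n(x)\big)\neq0\Big\}\longrightarrow0\qquad(m\to\infty),
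\end{equation}
where $\gamma_n(x)=w^{\eps'}_{n,\nu}(x+\theta)-w^\eps_{n,\nu}(x)\in\Z/p_\nu$.
\end{lemma}

\begin{proof}
Write $\Phi=(\Phi_1,\Phi_2)$. The function $\Phi_1(x,y)-x$ is $S^\eps$-invariant. By Proposition \ref{model}, $S^\eps$ is ergodic, so this function is a constant $\theta$.

Fix $\nu$ and put $p=p_\nu$. The function $A=\e(\Phi_{2,\nu}/p)$ has modulus one and satisfies
\[
A\circ S^\eps(x,y)=\e\big(\varphi^{\eps'}_\nu(x+\theta)/p\big)\,A(x,y).
\]
Expand $A(x,y)=\sum_\chi A_\chi(x)\chi(y)$ in the characters of $K$, and choose $\chi$ with $A_\chi\neq0$. Comparing coefficients gives
\[
A_\chi(x+1)\,\chi(\varphi^\eps(x))=\e\big(\varphi^{\eps'}_\nu(x+\theta)/p\big)\,A_\chi(x).
\]
So $|A_\chi|$ is a nonzero constant. The character $\chi$ involves finitely many coordinates. Raise the last equation to a power that is $1$ modulo $p$ and $0$ modulo the other primes involved in $\chi$. We obtain $a\in\Z/p$ and a measurable function $E$ of modulus one on $G$ such that
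\[
\frac{E(x+1)}{E(x)}=\e\Big(\frac{\varphi^{\eps'}_\nu(x+\theta)-a\varphi^\eps_\nu(x)}{p}\Big).
\]
If $t_m\in H_{m-1}\Z$, then $t_m\to0$ in $G$, and so $E(x+t_m)/E(x)\to1$ in measure. This ratio is a $p$th root of unity. Iterating the last equation, we see that \eqref{test} holds with
\[
\gamma_n(x)=w^{\eps'}_{n,\nu}(x+\theta)-a\,w^\eps_{n,\nu}(x).
\]
It remains to prove that $a=1$ and $\theta_*\in\Z$.

Take $t_m=H_{m-1}$. The terms of \eqref{test} with $n<m$ vanish identically. By \eqref{slow}, the terms with $n>m$, and the contributions of $v^\eps_m$ and $v^{\eps'}_m$, all vanish outside a set of measure at most $28H_{m-1}/h_m$. This tends to $0$ by \eqref{coprime}. Only the contribution of $u_m$ remains.

Adding $H_{m-1}$ to $x$ adds $Q_{m-1}$ to $d_m(x)$ modulo $R_m$. For $m>\st(\nu)$, let $\Delta_m$ be the function $\Delta$ of Lemma \ref{blocks} for the $\nu$th coordinate of $b_m$. We conclude that
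\begin{equation}\label{digits}
\kappa\big\{x:\ \Delta_m(d_m(x+\theta))\neq a\,\Delta_m(d_m(x))\big\}\longrightarrow0 .
\end{equation}
Write
\[
\theta_*\equiv j_mh_{m-1}+z_m\pmod{h_m},\qquad j_m\in\Z/R_m,\quad -h_{m-1}/2<z_m\leq h_{m-1}/2 .
\]
The event that adding $z_m$ to $x\bmod h_{m-1}$ produces no carry has probability at least $1/2$, and it is independent of $d_m(x)$. On this event, $d_m(x+\theta)=d_m(x)+j_m$ in $\Z/R_m$. If $(a,j_m)\neq(1,0)$, Lemma \ref{blocks} therefore shows that the measure in \eqref{digits} is at least $1/200$.

Hence $a=1$, and $j_m=0$ for all large $m$. For such $m$, both $z_m$ and $z_{m+1}$ represent $\theta_*$ modulo $h_m$, and both lie in $(-h_m/2,h_m/2]$. So they are equal. The sequence $(z_m)$ is eventually constant, and its limit is $\theta_*$.
\end{proof}

\begin{proposition}\label{nobranch}
If one of $S^0,S^1$ is a factor of the other, then $\cT$ has an infinite branch.
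\end{proposition}

\begin{proof}
Let $\Phi$ be a factor map from $S^\eps$ to $S^{\eps'}$, where $\{\eps,\eps'\}=\{0,1\}$. Let $\theta$ be given by Lemma \ref{rigid}. After composing $\Phi$ with the power $(S^{\eps'})^{-\theta_*}$, we may assume that $\theta_*=0$.

\smallskip
{\bf Claim.} For every node $\nu$, we have $\|\delta_{\nu,m}(\theta)\|\to0$ as $m\to\infty$.

Since $\theta_*=0$, the functions $u_n$ cancel in $\gamma_n$. For $n>\st(\nu)$ we get
\[
\gamma_n(x)=\psi\big(\xi_{\nu,n}x+\eps c_\nu+\delta_{\nu,n}(\theta)\big)-\psi\big(\xi_{\nu,n}x+\eps c_\nu\big),
\]
and $\gamma_n=0$ for the other values of $n$. By \eqref{coprime}, the real number $H_{m-1}\xi_{\nu,m}$ lies in $(0,2^{-m}]$. So there is a multiple $t_m$ of $H_{m-1}$ with
\[
\|\xi_{\nu,m}t_m-1/2\|\leq2^{-m}.
\]
After reducing it modulo $H_m$, we may assume that $0\leq t_m<H_m$.

Apply \eqref{test} to this sequence. The terms with $n<m$ vanish identically. By \eqref{slow}, those with $n>m$ vanish outside a set of measure at most $16H_m/h_{m+1}$, which tends to $0$. Thus
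\[
\kappa\{\gamma_m(x+t_m)\neq\gamma_m(x)\}\longrightarrow0 .
\]
On the other hand, $\psi(t+1/2)=1-\psi(t)$. So \eqref{arcs} gives
\[
\kappa\{\gamma_m(x+t_m)\neq-\gamma_m(x)\}\longrightarrow0 .
\]
As $p_\nu$ is odd, it follows that $\kappa\{\gamma_m\neq0\}\to0$. By \eqref{arcs} again, this measure is at least $2\|\delta_{\nu,m}(\theta)\|-2/h_m$. This proves the claim.

\smallskip
Suppose that $\nu$ is the root, or that $\theta_\nu\neq0$. If $\theta_\eta=0$ for every child $\eta$ of $\nu$ with $\bar\eta\in\cT$, then \eqref{defect} shows that $\delta_{\nu,m}(\theta)$ is a nonzero constant. This contradicts the claim. So $\nu$ has a child $\eta$ with $\bar\eta\in\cT$ and $\theta_\eta\neq0$. Starting at the root and repeating this step, we obtain an infinite chain of nodes. Their labels form a branch of $\cT$.
\end{proof}

We can now assemble the main result.

\begin{proof}[Proof of Theorem \ref{main}]
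Let $B^\eps_\cT$ be the diagram that Proposition \ref{model} associates to $S^\eps$. That proposition gives the continuity and assertion (1). It also gives the last assertion, since $S^\eps$ is an extension of the odometer $G$ by the group $K$. Assertions (2) and (3) are Propositions \ref{branch} and \ref{nobranch}.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
Fix a measure isomorphism between $G\times K$ and $[0,1]$. The maps $\cT\mapsto(S^0,S^1)$ and $\cT\mapsto(B^0_\cT,B^1_\cT)$ are continuous. By Theorem \ref{main}, the preimage of each relation in question is the set of trees with an infinite branch. This set is complete analytic.
\end{proof}

The following example shows that the obstruction to isomorphism need not be visible in any of the finite group extensions of $G$ from which $S^0$ and $S^1$ are built.

\begin{example}
Let $\cT$ be the tree of strictly decreasing sequences. It has no infinite branch, so neither of $S^0,S^1$ is a factor of the other. Each $S^\eps$ is the inverse limit of its factors $S^\eps_M$ on $G\times K_M$.

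Fix $M$, and run the proof of Proposition \ref{branch} with the finite sequence $(M+1,M,\dots,1)$ in place of a branch. Nodes in $N_M$ have length at most $M$. So the construction gives $\sum_m\|\delta_{\nu,m}(\theta)\|<\infty$ for all $\nu\in N_M$. Hence $S^0_M$ and $S^1_M$ are isomorphic for every $M$.
\end{example}

\begin{remark}
By Lemma \ref{rigid} with $\eps=\eps'$, a rotation of $G$ lifts to an automorphism of $S^\eps$ only if $\theta_*\in\Z$. For an ergodic system with discrete spectrum, every rotation of a factor would lift. So the Vershik systems of Theorem \ref{main} are not odometers, and by \cite{DM} they are conjugate to subshifts.
\end{remark}

\begin{remark}
Two cases are left open. Our examples have eigenvalues, so they do not decide whether isomorphism is Borel for weakly mixing transformations of finite rank. Also, we do not know whether three can be replaced by two in Corollary \ref{cor2}.
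\end{remark}

\end{document}
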